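\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

\title{Vertical edge profiles and the Gumbel law\\ for the largest eigenvalue of Gaussian band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

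\begin{abstract}
A random band matrix of size $N$ and width $W$ has independent entries, up to symmetry, which vanish beyond a distance of order $W$ from the diagonal. Sodin \cite{Sodin} showed that the spectral edge undergoes a transition at $W\asymp N^{5/6}$, with Tracy--Widom fluctuations above this threshold. We determine the fluctuations of the largest eigenvalue below it. For real or complex Gaussian entries and $\log N\ll W\ll N^{5/6}$, we prove convergence to the Gumbel law. We compute the scale of the fluctuations and, to first order, the distance to the edge. For the complex block band model, the Gumbel law holds for every $W\ll N^{5/6}$. The proof rests on the asymptotics of high moments. In the block model, these moments are sums over labelled plane trees whose weight depends only on the vertical edge profile. The product formula of \cite{DMD} for the number of trees with a given profile reduces them to a variational problem, which we solve exactly.
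\end{abstract}

\section{Introduction}

We consider the top of the spectrum of one-dimensional random band matrices. These matrices interpolate between Wigner matrices and random Schr\"odinger operators, and are a standard model for the transition between the two. Let $N$ be the size of the matrix and $W$ the width of the band, and normalize the variances so that each row sums to $1$. When $W\to\infty$, the spectral distribution converges to the semicircle law on $[-2,2]$. The largest eigenvalue $\lmax$ tends to $2$ if $W\gg\log N$, and to infinity if $W\ll \log N$ \cite{BvH,BMP,Sodin}.

\medskip

The finer structure of the edge was found by Sodin \cite{Sodin}, for entries of constant modulus, after non-rigorous work of Silvestrov \cite{Silvestrov}. If $W\gg N^{5/6}$, then $\lmax$ has Tracy--Widom fluctuations. If $1\ll W\ll N^{5/6}$, then about $N/W^{6/5}$ eigenvalues lie within distance $W^{-4/5}$ of the edge. Their rescaled counting measure has a deterministic limit, with tail at most $C\exp(-cu^{5/4})$. Liu and Zou \cite{LZ} extended this analysis to the critical window and to higher dimensions. Below the threshold, $\lmax$ lies far out in the tail of the limiting measure, where these results do not describe it. To our knowledge, both its limit law and the first-order asymptotics of $\lmax-2$ have remained open.

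\medskip

The main goal of this paper is to solve this problem for Gaussian entries. Our starting point is a recent result of Dan and Metz-Donnadieu \cite{DMD} on plane trees with integer labels. The vertical edge profile of such a tree records how many edges go from label $k$ to label $j$. From the Markov property of this profile \cite{MD}, they deduce that the number of trees with a given profile is a product of one factor per label (see \cite{BM,BMC} for earlier formulas of this kind). We observe that, through the bijection of Chapuy, F\'eray and Fusy \cite{CFF}, the moments of a block band matrix count labelled trees with one further factor per label. Their growth rate is therefore the maximum of a local functional of the profile, and we find this maximum explicitly. A link between maps of positive genus and vertical profiles of trees was first used by Chapuy \cite{Chapuy}, in fixed genus.

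\medskip

Two more steps lead to the limit law. A comparison of diagrams carries the growth rate over to general bands, to real entries and to much lower moments. This gives the tail of $\lmax$ in a box, but only on a logarithmic scale. Ehrhard's inequality \cite{Ehrhard} then allows us to differentiate this estimate, which is enough for an extreme value theorem. We obtain the following results.
\begin{itemize}[label=\scriptsize$\bullet$]
\item Theorem \ref{thm:main}: the Gumbel law for real and complex band matrices with $\log N\ll W\ll N^{5/6}$.
\item Theorem \ref{thm:block}: the Gumbel law for complex block band matrices with $W=O(\log N)$.
\item Theorem \ref{thm:moments} and Corollary \ref{cor:dos}: the growth rate of high moments and the tail of the density of states, with exact constants.
\end{itemize}

\section{Main results}

\subsection{Models of band matrices}

Fix a constant $C_0\geq1$ and a sequence $\epsilon_\ell\to0$. For $W\geq 1/2$, let $g_\ell$ be the centred Gaussian density on $\mathbb R$ with variance $W^2\ell$.

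\begin{definition}
A \emph{band of width $W$} is a symmetric stochastic matrix $S$ on $\Z$, invariant under translation by some positive integer $P\leq C_0W$, such that for all $x,y\in\Z$ and $\ell\geq1$:
\begin{enumerate}[label=\upshape(S\arabic*)]
\item $S(x,y)=0$ if $|x-y|>C_0W$, and $S^\ell(x,y)\leq C_0\,g_{C_0\ell}(x-y)$;
\item $|S^\ell(x,y)-g_\ell(x-y)|\leq \epsilon_\ell/(W\sqrt\ell)$.
\end{enumerate}
\end{definition}

By the local limit theorem and the usual Gaussian bounds, the two standard examples satisfy these conditions uniformly in the integer $K\geq1$:
\begin{itemize}[label=\scriptsize$\bullet$]
\item the \emph{flat band} $S(x,y)=\frac1{2K+1}\mathbf 1_{|x-y|\leq K}$, with $W^2=K(K+1)/3$;
\item the \emph{block band}, or Wegner orbital model, $S(x,y)=\frac1{3K}\mathbf 1_{|\lceil x/K\rceil-\lceil y/K\rceil|\leq1}$, with $W^2=2K^2/3$.
\end{itemize}
Let $\beta\in\{1,2\}$. We write $H=(H_{xy})_{x,y\in\Z}$ for the centred Gaussian matrix, real symmetric if $\beta=1$ and complex Hermitian if $\beta=2$, such that
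\[
\EE[H_{xy}H_{x'y'}]=S(x,y)\big(\mathbf 1_{x=y',\,y=x'}+\mathbf 1_{\beta=1}\mathbf 1_{x=x',\,y=y'}\big).
\]
Its restriction to an interval $\Lambda$ is denoted by $H_\Lambda$. When $N$ is a multiple of $P$, the \emph{periodic band matrix} $H_N$ is defined in the same way on $\Z/N\Z$, with $S$ reduced modulo $N$. The band may depend on $N$.

\subsection{The largest eigenvalue}

\begin{theorem}\label{thm:main}
Let $\beta\in\{1,2\}$, and assume that $W/\log N\to\infty$ and $W/N^{5/6}\to0$. Set
\begin{equation}\label{eq:Adelta}
A=\log\frac{N}{W^{6/5}},\qquad \delta=\Big(\frac{5A}{12\beta W}\Big)^{4/5}.
\end{equation}
There are numbers $\hat E_N=2+(1+o(1))\,\delta$ such that, for every $y\in\mathbb R$,
\[
\PP\Big(\frac{5A}{4\delta}\big(\lmax(H_N)-\hat E_N\big)\leq y\Big)\longrightarrow \exp(-e^{-y}).
\]
\end{theorem}

For narrower bands, $\lmax$ stays away from $2$. To describe it in the block model, define for $\omega>0$
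\[
E^2=\frac{(4+2\cosh\omega)^2}{3(1+2\cosh\omega)},\qquad
\varrho=\frac{(4+2\cosh\omega)\sinh\omega}{1+2\cosh\omega},\qquad I=\varrho-2\omega,
\]
with $E>0$. Differentiating, we get
\begin{equation}\label{eq:Legendre}
\frac{dI}{d\omega}=\frac{4(\cosh\omega-1)\sinh^2\omega}{(1+2\cosh\omega)^2}=\varrho\,\frac{d\log E^2}{d\omega}.
\end{equation}
In particular $E-2$, $\varrho$ and $I$ are increasing bijections of $(0,\infty)$, so we may regard $I$ as a smooth function of $E\in(2,\infty)$. We have $I(E)\sim 3E^2/2$ and $I'(E)\sim3E$ as $E\to\infty$.

\begin{theorem}\label{thm:block}
Consider the block band with $\beta=2$ and $1\leq K=O(\log N)$. Let $E_N>2$ be the solution of $K\,I(E_N)=\log N$. There are numbers $\hat E_N\sim E_N$ such that, for every $y\in\mathbb R$,
\[
\PP\Big(K\,I'(E_N)\big(\lmax(H_N)-\hat E_N\big)\leq y\Big)\longrightarrow \exp(-e^{-y}).
\]
\end{theorem}

\begin{remark}
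For the complex block model, the two theorems cover the whole range $W\ll N^{5/6}$. For the other models we do not treat $W=O(\log N)$. The centring $\hat E_N$ is defined as a quantile, and we compute it only to first order. We do not study the joint law of several eigenvalues.
\end{remark}

\subsection{High moments and the density of states}

Let $\Cat_n$ be the $n$-th Catalan number. Throughout the paper we write
\[
m_n=\frac1P\sum_{x=1}^P\EE\big[(H^{2n})_{xx}\big],\qquad X=\frac{n^{5/4}}W.
\]

\begin{theorem}[Moment formulas]\label{thm:moments}\leavevmode
\begin{enumerate}
\item For the block band with $\beta=2$, if $K\to\infty$ and $n/K\to\varrho(\omega)$, then
\[
\frac1K\log m_n\longrightarrow \varrho\log E^2-I .
\]
\item For any band and $\beta\in\{1,2\}$, if $n/W\to0$ and $X\to\infty$, then
\[
\log\frac{m_n}{\Cat_n}\sim\frac{X^4}{5(3\beta)^4}.
\]
\end{enumerate}
\end{theorem}

The density of states is the symmetric probability measure with even moments $m_n$. Let $\mathcal N(E)$ be the mass that it gives to $(E,\infty)$.

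\begin{corollary}\label{cor:dos}
For any band, if $\delta\to0$ and $W\delta^{5/4}\to\infty$, then
\[
\log\big(W^{6/5}\mathcal N(2+\delta)\big)\sim-\frac{12\beta}5\,W\delta^{5/4}.
\]
For the block band with $\beta=2$ and for $E>2$, we have $K^{-1}\log\mathcal N(E)\to-I(E)$ as $K\to\infty$.
\end{corollary}

\begin{remark}
With a fixed number of blocks, large deviations of $\lmax$ have been studied through spherical integrals \cite{DGH,Husson}. For $\beta=2$, the constant in Theorem \ref{thm:moments}.2 agrees with the one suggested by the bijection of \cite{CMS} and the behaviour $t_g\asymp(1440g/e)^{-g/2}$ of the map asymptotics constants \cite{BGR}. We do not use these results.
\end{remark}

\section{Preliminaries}

The letters $c,C$ denote positive constants, which do not depend on $n$, $W$ or $N$.

\subsection{Gluings and their schemes}

We recall the decomposition of maps into trees, cores and schemes. It is used in \cite{CMS} and, in terms of non-backtracking walks, in \cite{Sodin}.

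A \emph{gluing} of $p$ rooted $2n$-gons is a pairing of their sides. Paired sides are identified orientably if $\beta=2$, and in either of the two ways if $\beta=1$. Accordingly, all maps below are orientable if $\beta=2$ and lie on arbitrary surfaces if $\beta=1$. By Wick's formula, $\EE(\tr H_\Lambda^{2n})^p$ is a sum over gluings and over assignments of sites of $\Lambda$ to their vertices. Each term is the product of $S$ over the edges, and is nonnegative.

The \emph{weight} of a connected gluing is the corresponding sum over assignments in $\Z$ modulo translation by $P$, divided by $P$. Thus $m_n$ is the total weight of the gluings of one polygon. The \emph{rank} $b$ of a connected graph is the number of edges outside a spanning tree.

If $b\geq1$, erasing leaves repeatedly leaves the \emph{core} of the gluing. It has the same weight, because $S$ is stochastic. A face of degree $2k$ of the core is brought back to degree $2n$ by grafting a forest of $2k$ trees with $n-k$ edges. By the cyclic lemma there are $\frac kn\binom{2n}{n-k}$ such forests, and moving the root of the face contributes a factor $n/k$. We will use
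\begin{equation}\label{eq:binom}
\binom{2n}{n-k}\leq C\,4^nn^{-1/2}e^{-k^2/n}.
\end{equation}
For any $\eta>0$, the lower bound $c\,4^nn^{-1/2}e^{-(1+\eta)k^2/n}$ holds when $k/n$ is small enough.

If $b=1$, the core is a cycle. If $b\geq2$, it is obtained from a map $G$ with all degrees at least $3$, called the \emph{scheme}, by replacing each edge $e$ with a path of length $\ell_e\geq1$. The number $|G|$ of edges is at most $3b-3$, with equality when $G$ is cubic. We write $w(G,\ell)$ for the weight, in which the edge $e$ now carries the kernel $S^{\ell_e}$, and $|\ell|=\sum_e\ell_e$. The contribution of rank $b\geq2$ to $m_n$ is
\begin{equation}\label{eq:scheme}
m_{n,b}=\sum_G\frac1{|G|}\sum_{\ell}|\ell|\binom{2n}{n-|\ell|}\,w(G,\ell),
\end{equation}
where $G$ ranges over rooted one-face schemes of rank $b$. Rank $0$ contributes $\Cat_n$.

\subsection{Two combinatorial lemmas}

\begin{lemma}\label{lem:count}
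There are at most $C^bb^{\,b-f/2}$ rooted cubic maps of rank $b$ with $f$ faces, and at most $C^bb^b$ rooted schemes of rank $b$. A given cubic graph of rank $b$ underlies $2^b$ times as many rooted maps for $\beta=1$ as for $\beta=2$.
\end{lemma}

\begin{proof}
Build the map from its root vertex, treating one free half-edge at a time in a fixed order. This half-edge is either attached to a new vertex or paired with another free half-edge. There are $b$ steps of the second kind. For $\beta=1$ each of them may be twisted or not, which gives the last claim.

A step of the second kind has at most $12b$ outcomes and completes at most two faces. It completes a face only if the two half-edges are consecutive along the boundary, which leaves at most four outcomes. This gives the first bound. Finally, by splitting vertices, we see that every rooted scheme is a contraction of a rooted cubic map with the same rank and the same number of faces.
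\end{proof}

For a connected graph $G$ of rank $b$, define
\[
\Psi_G(r)=\sum_{T}\prod_{e\notin T}r_e,\qquad
v(G)=(2\pi)^{-b/2}\int_{(0,\infty)^{|G|}}e^{-|r|}\,\Psi_G(r)^{-1/2}\,dr,
\]
where $T$ ranges over spanning trees. Keeping one tree shows that $v(G)\leq1$. Let $\PP_G$ be the probability measure proportional to the integrand. Since $\Psi_G$ is affine in each variable with nonnegative coefficients,
\begin{equation}\label{eq:cond}
\text{the density of $r_e$ given the other variables is at most } C(1+r_e^{-1/2})e^{-r_e}.
\end{equation}
By homogeneity, $|r|$ has the Gamma law of parameter $|G|-b/2$ and is independent of $r/|r|$.

\begin{lemma}\label{lem:minor}
For every $\eta>0$ there is a constant $C_\eta$ with the following property. If the connected graph $G$ is obtained from the connected graph $G'$ by deleting or contracting $j$ edges, then
\[
v(G)\leq e^{\eta|G|}\,C_\eta^{\,j}\,v(G').
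\]
\end{lemma}

\begin{proof}
By induction on $j$, the trace on $G$ of a spanning tree of $G'$ differs from a spanning tree of $G$ by at most $j$ edges. Hence, if the $j$ extra variables lie in $(0,1]$ and $\varepsilon\in(0,1)$,
\[
\Psi_{G'}\leq(2/\varepsilon)^j\,\Psi_G\prod_{e\in G}\big(1+\varepsilon(r_e+r_e^{-1})\big).
\]
By \eqref{eq:cond}, the mean of $\log(1+\varepsilon(r_e+r_e^{-1}))$ under $\PP_G$ is at most $\eta$ for small $\varepsilon$. Jensen's inequality gives the result.
\end{proof}

\subsection{A priori bounds}

The diameter of an assignment is the diameter of the set of sites that it uses. Let $m_n^{\geq L}$ be the contribution to $m_n$ of the assignments of diameter at least $L$.

\begin{lemma}\label{lem:rough}\leavevmode
\begin{enumerate}
\item Let $\Lambda$ be an interval whose length is a multiple of $P$ and at least $n^{3/2}$. For every integer $p\geq1$,
\[
\EE(\tr H_\Lambda^{2n})^p\leq C_p\,(|\Lambda|\,\Cat_n)^p\,e^{C_pX^4}.
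\]
\item For every $L\geq0$, we have $m_n^{\geq L}\leq C\,\Cat_n\exp\big(CX^4-L/(Wn^{1/4})\big)$. The same bound holds on $\Z/N\Z$ if $N\geq Wn^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For point 1, it suffices to bound the total weight of the connected gluings of $p$ polygons by $C4^{np}n^{-3/2}e^{CX^4}$, with constants depending on $p$.

Let $b\geq2$, and fix a scheme and its lengths. A face of degree $2k$ in the core has $2k$ possible roots. By \eqref{eq:binom}, the number of gluings is therefore at most $C4^{np}e^{-c|\ell|^2/n}$. We bound the kernels outside a spanning tree $T$ by their supremum, and sum the others. This gives
\[
w(G,\ell)\leq\prod_{e\notin T}\frac{C}{W\sqrt{\ell_e}}.
\]
Put $s=\sqrt{b/n}\leq\sqrt p$, so that $e^{-c|\ell|^2/n}\leq C^be^{-s|\ell|}$. Summing over $\ell$, and then over $G$ with Lemma \ref{lem:count}, we find that rank $b$ contributes at most
\begin{equation}\label{eq:roughb}
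4^{np}\,C^bb^b\,W^{-b}s^{-(5b/2-3)}\leq 4^{np}n^{-3/2}\,(CX)^b\,b^{-b/4}.
\end{equation}
Rank $1$ occurs only for $p\leq2$, and contributes at most
\[
C4^{np}n^{-p/2}\sum_{\ell\geq1}\ell^{p-1}\frac{e^{-c\ell^2/n}}{W\sqrt\ell}\leq C4^{np}n^{-3/2}X.
\]
Rank $0$ occurs only for $p=1$. Point 1 follows by summing over $b$.

\medskip
For point 2, take $p=1$ and measure distances in units of $Wn^{1/4}$. We repeat the computation with the exponential of the diameter as an extra factor. The diameter is at most the sum of the oscillations along the paths of the core, plus twice the largest displacement within a grafted tree.

By (S1) and chaining, the oscillation of $\ell$ steps of the chain $S$ is sub-Gaussian with variance $C\ell/\sqrt n$. A path in $T$ thus costs a factor $Ce^{C\ell_e/\sqrt n}$. A path outside $T$ has both ends fixed. We cut it into two halves, use $e^{u+u'}\leq e^{2u}+e^{2u'}$, and in each term bound the kernel of the other half by its supremum. The cost is again $Ce^{C\ell_e/\sqrt n}$, and this is immediate if $\ell_e=1$. On $\Z/N\Z$ the supremum is at most $C/(W\sqrt\ell)+C/N\leq Ce^{\ell/\sqrt n}/(W\sqrt\ell)$, so the same bounds hold.

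The contour walk $Z$ of the uniform grafted forest is a cyclic shift of a simple random walk bridge from $0$ to $-2|\ell|$. By Hoeffding's inequality and chaining,
\[
Y=\max_{i\neq j}\frac{|Z_i-Z_j|}{n^{1/4}|i-j|^{1/4}}
\]
is at most $C|\ell|/\sqrt n$ plus a sub-Gaussian variable of bounded variance. Given the forest, the displacements at contour times $i$ and $j$ differ by a sub-Gaussian variable of variance $CY(|i-j|/n)^{1/4}$. Chaining once more, the trees cost a factor $C\,\EE e^{CY}\leq Ce^{C|\ell|/\sqrt n}$. The same argument applies to the single tree in rank $0$.

The total cost is $C^{b+1}e^{C|\ell|/\sqrt n}$, which only changes the constants in point 1. We conclude by Markov's inequality.
\end{proof}

\section{Some asymptotic formulas}

This section contains the proof of Theorem \ref{thm:moments}. In the first two subsections, $S$ is the block band and $\beta=2$.

\subsection{From moments to edge profiles}

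Let $\mathbb T_n$ be the set of rooted plane trees with $n$ edges and integer labels, such that the root has label $0$ and labels change by at most $1$ along edges. For such a tree, $\xi_{kj}$ is the number of edges from a parent labelled $k$ to a child labelled $j$. Let $n_k=\mathbf 1_{k=0}+\sum_j\xi_{jk}$ be the number of vertices labelled $k$, and let $\kappa_k=\sum_j\xi_{kj}$.

Suppose that $\{k:n_k>0\}$ is an interval $[M_*,M^*]$ and that $\xi_{kj}=0$ whenever $n_k=0$. By \cite[Corollary 2.12]{DMD}, the number of trees with profile $\xi$ is
\begin{equation}\label{eq:product}
\prod_{k=1}^{M^*}\xi_{k-1,k}\prod_{k=M_*}^{-1}\xi_{k+1,k}\ \prod_{k=M_*}^{M^*}\frac{(n_k+\kappa_k-1)!}{n_k!\,\xi_{k,k-1}!\,\xi_{k,k}!\,\xi_{k,k+1}!}.
\end{equation}

\begin{lemma}\label{lem:trees}
Let $\gamma_m=(2K)^{-m}\,m!\,[z^m]\exp(2K\artanh z)$. Then
\[
m_n=3^{-n}\sum_{\mathbb T_n}\prod_{k\in\Z}\gamma_{n_k}.
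\]
\end{lemma}

\begin{proof}
Label each vertex of a gluing by the index of its block. Then $K(3K)^nm_n$ counts labelled one-face maps, modulo a shift of the labels, with weight $K$ per vertex.

By \cite[Theorem 5]{CFF}, $2^{n+1}$ copies of the set of rooted orientable one-face maps with $n$ edges are in bijection with the plane trees with $n$ edges equipped with a permutation of their vertices, all of whose cycles have odd length and carry a sign. The graph of the map is recovered by merging the vertices of each cycle. A labelling of the map is thus a labelling of the tree which is constant on cycles.

Given the labelled tree, we must choose one such permutation for each label, with weight $2K$ per cycle. On $m$ points, the total weight is $(2K)^m\gamma_m$.
\end{proof}

For $\mu\geq0$, define $z\in[0,1)$ and $h(\mu)$ by
\begin{equation}\label{eq:h}
\mu=\frac{2z}{1-z^2},\qquad h(\mu)=-\mu\log(1-z^2)-\mu+2\artanh z .
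\end{equation}
Then $h(0)=0$ and $h'(\mu)=-\log(1-z^2)$. So $h$ is nonnegative, strictly convex and superadditive, and $h(\mu)=O(\mu^3)$ near $0$. For $m\geq1$ we have
\begin{equation}\label{eq:gamma}
\gamma_m\leq e\sqrt m\,e^{Kh(m/K)},\qquad\text{and}\qquad \gamma_m\leq e^{m^3/K^2}\ \text{ if } m\leq K.
\end{equation}
The first bound is Cauchy's inequality at the point $z$ associated with $\mu=m/K$. The second holds because there are at most $m^j/j$ cycles of length $j$, each of relative weight $(2K)^{1-j}$. If $m/K\to\mu>0$, the local limit theorem for the $K$-th power of $(1+z)/(1-z)$ gives $\gamma_m=e^{Kh(\mu)+o(K)}$.

Now let $\xi=(\xi_{kj})_{|k-j|\leq1}$ be any summable family of nonnegative reals, with total mass $|\xi|$. Put $\mu_k=\sum_j\xi_{jk}$ and $d_k=\mu_k+\sum_j\xi_{kj}$. For a nonnegative vector $a$, let $\Ent(a)=\sum_ia_i\log(|a|/a_i)$. Define
\[
\mathcal E(\xi)=\sum_k\Ent(\mu_k,\xi_{k,k-1},\xi_{k,k},\xi_{k,k+1}),\qquad F(\xi)=\mathcal E(\xi)+\sum_kh(\mu_k).
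\]
The function $\Ent$ is concave and homogeneous, and
\[
0\leq\Ent(a+a')-\Ent(a)\leq|a'|\log4+\Ent(|a|,|a'|).
\]
Summing over $k$ shows that $F$ is uniformly continuous on bounded subsets of $\ell^1$.

\begin{proposition}\label{prop:laplace}
If $K\to\infty$ and $n/K\to\varrho>0$, then $K^{-1}\log(3^nm_n)\to F^*:=\sup_{|\xi|=\varrho}F(\xi)$.
\end{proposition}

\begin{proof}
Consider an integer profile of mass $n$ which occupies $M$ labels and for which \eqref{eq:product} is nonzero. By Stirling's formula, \eqref{eq:product} equals $\exp(K\mathcal E(\xi/K)+O(M\log n))$. The lower bound follows, since $F^*$ is approached by profiles that are positive on a finite interval containing $0$ and vanish elsewhere.

For the upper bound we first reduce the number of labels. Let $M=\lceil\sqrt n\rceil$. For each tree there is $r\in\{0,\dots,M-1\}$ such that at most $n/M$ edges have their parent label in $r+M\Z$. Fold $\Z$ onto $[r-M,r]$ by reflections at the points of $r+M\Z$, and apply this folding to the labels. The result is again in $\mathbb T_n$. Starting from the root, the original labels can be recovered with at most $n/M$ binary choices. Each folded tree thus has at most $M2^{n/M}=e^{o(K)}$ preimages.

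We use the first bound in \eqref{eq:gamma} when $n_k>\sqrt n$, and the second one otherwise. This gives
\[
\prod_k\gamma_{n_k}\leq\exp\Big(K\sum_kh(n_k/K)+o(K)\Big).
\]
Folding increases the sum on the right, since $h$ is superadditive. There are $e^{O(M\log n)}$ folded profiles, and each contributes at most $e^{KF^*+o(K)}$.
\end{proof}

\subsection{The optimal profile (Theorem \ref{thm:moments}.1)}

Write $(JR)_k=R_{k-1}+R_k+R_{k+1}$. The maximizers of $F$ will be described by pairs of solutions of
\begin{equation}\label{eq:BDG}
R_k\big(1-(JR)_k\big)=t,\qquad k\in\Z,
\end{equation}
where $t>0$. This recurrence was solved by Bouttier, Di Francesco and Guitter \cite{BDG}. We need their solution with the opposite sign of its free parameter. For $\omega,\alpha>0$, set
\begin{equation}\label{eq:soliton}
a=\frac1{4+2\cosh\omega},\qquad \tau_k=1+\alpha e^{-\omega k},\qquad R_k^-=a,\qquad R^+_k=a\,\frac{\tau_{k-1}\tau_{k+2}}{\tau_k\tau_{k+1}}.
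\end{equation}
The difference $D=R^+-R^-$ equals $D_k=2a\sinh\omega\,(\tau_{k+1}^{-1}-\tau_k^{-1})>0$, and one checks that $R_k^+(JD)_k=(1-3a)D_k$. Hence both $R^-$ and $R^+$ solve \eqref{eq:BDG} with $t=a(1-3a)=1/(3E^2)$. By telescoping,
\begin{equation}\label{eq:sums}
\sum_kD_k=2a\sinh\omega=2t\varrho(\omega),\qquad\sum_k\log\frac{R_k^+}{R_k^-}=2\omega.
\end{equation}

\begin{lemma}\label{lem:classify}
Every pair of positive solutions $R^-<R^+$ of \eqref{eq:BDG} with summable difference is of the form \eqref{eq:soliton}.
\end{lemma}

\begin{proof}
Positive solutions take values in $(t,1)$, and any two of them satisfy
\begin{equation}\label{eq:diff}
J(R-R')=t\,\frac{R-R'}{RR'}.
\end{equation}
The iterates of $r\mapsto t+3r^2$ started at $0$ stay below $R^-$, so they converge to a constant solution $a\leq R^-$. Let $D=R^+-R^-$ and $U=R^--a$. By \eqref{eq:diff} and the symmetry of $J$,
\[
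\sum_k\frac{U_kD_k}{R_k^-}\Big(\frac1a-\frac1{R_k^+}\Big)=0.
\]
Therefore $U=0$. The equation for $R^+$ now reads $(1-4a)D_k=a(D_{k-1}+D_{k+1})+D_k(JD)_k$. Multiplying it by $D_{k+1}-D_{k-1}$ shows that
\[
(1-4a)D_kD_{k+1}-a(D_k^2+D_{k+1}^2)-D_kD_{k+1}(D_k+D_{k+1})
\]
does not depend on $k$. This quantity vanishes, since $D_k\to0$. It follows that $1-4a=2a\cosh\omega$ for some $\omega>0$, that $D_1/D_0\in(e^{-\omega},e^\omega)$, and that this ratio determines $D_0$, hence all of $D$. In \eqref{eq:soliton} the ratio is $e^{-\omega}\tau_0/\tau_2$, which takes every value in this interval as $\alpha$ varies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}.1]
By Proposition \ref{prop:laplace}, we must show that $F^*=\varrho\log(3E^2)-I$.

\smallskip\noindent\emph{A candidate.} Starting from \eqref{eq:soliton}, set
\begin{equation}\label{eq:candidate}
R=\frac{R^++R^-}2,\qquad z=\frac{D}{2R},\qquad\xi_{kj}=\frac{D_kR_j}t.
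\end{equation}
By \eqref{eq:BDG} and \eqref{eq:diff}, we have $R(1-JR)=t/(1-z^2)$, $\mu=2z/(1-z^2)$, $d=D/t$ and $\mu=d(1-JR)$. Thus $\mathcal E(\xi)=-\sum_k\mu_k\log(t/(1-z_k^2))$. From \eqref{eq:h} and \eqref{eq:sums}, we get $|\xi|=\frac12\sum_kd_k=\varrho$ and
\[
F(\xi)=-\varrho\log t-\varrho+2\omega=\varrho\log(3E^2)-I.
\]
By \eqref{eq:Legendre},
\begin{equation}\label{eq:gain}
F(\xi)-\varrho\log12=\int_0^\omega\varrho'\,\log(E^2/4)>0.
\end{equation}

\noindent\emph{Existence of a maximizer.} We argue by concentration-compactness \cite{Lions}. Gibbs' inequality with the weights $(\frac12,\frac16,\frac16,\frac16)$ gives $\mathcal E(\xi)\leq|\xi|\log12$ for every $\xi$. Since $h(\mu)=O(\mu^3)$, \eqref{eq:gain} shows that $\max_k\mu_k$ stays bounded away from $0$ along a maximizing sequence. After translations and extraction, the sequence converges pointwise to some $\xi\neq0$.

By strict convexity of $h$, we have $F(\xi')<|\xi'|F^*/\varrho$ whenever $0<|\xi'|<\varrho$. Split each term of the sequence into its parts inside and outside a large window. Since $F$ is local and uniformly continuous, we obtain $F^*\leq F(\xi)+(\varrho-|\xi|)F^*/\varrho$. This forces $|\xi|=\varrho$ and $F(\xi)=F^*$.

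\smallskip\noindent\emph{Identification.} Suppose that $\mu_k>0$ and $\xi_{kj}=0$. Raising $\xi_{kj}$ to $\varepsilon$ gains at least $\varepsilon\log(\mu_k/\varepsilon)$, while restoring the mass costs $O(\varepsilon)$. This is impossible at a maximizer, so all coordinates of $\xi$ are positive. The partial derivatives
\[
\frac{\partial F}{\partial\xi_{kj}}=\log\frac{d_k}{\xi_{kj}}+\log\frac{d_j}{\mu_j}-\log(1-z_j^2)
\]
then have a common value $-\log t$, where $z_j$ is associated with $\mu_j$ by \eqref{eq:h}. In other words, $\xi_{kj}=d_kR_j$ with $R_j=td_j/(2z_j)$. Summing over each index gives $\mu=d(1-JR)=R\,Jd$, that is,
\[
1-JR=\frac t{R(1-z^2)},\qquad J(Rz)=\frac{tz}{R(1-z^2)}.
\]
Hence $R^\pm=R(1\pm z)$ are positive solutions of \eqref{eq:BDG}, with summable difference $td$. By Lemma \ref{lem:classify}, $\xi$ is of the form \eqref{eq:candidate}. Its mass determines $\omega$, which ends the proof.
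\end{proof}

\subsection{Moments near the edge (Theorem \ref{thm:moments}.2)}

We return to a general band. Let $V_b$ be the sum of $v(G)$ over rooted one-face cubic maps of rank $b$, and define
\[
a_b=\Big(\frac e{5b}\Big)^{5b/4},\qquad\mathcal T_\beta(X)=1+\sum_{b\geq2}V_b\,a_b\,X^b.
\]
This function does not depend on the band. By Lemma \ref{lem:count}, its $b$-th term is at most $(CX)^bb^{-b/4}$.

\begin{proposition}\label{prop:sandwich}
For every $\eta>0$ there are $\theta,C>0$ such that, whenever $n\leq\theta W$,
\[
C^{-1}\mathcal T_\beta(e^{-\eta}X)\leq\frac{m_n}{\Cat_n}\leq C\,\mathcal T_\beta(e^{\eta}X).
\]
\end{proposition}

\begin{proof}
It is enough to prove this with $O(\eta)$ in place of $\eta$.

\smallskip\noindent\emph{Comparison of weights.} Extend $S^\ell$ to $\mathbb R^2$ as a step function, so that $w(G,\ell)$ becomes an integral. If each $S^{\ell_e}$ is replaced by $g_{\ell_e}$, the matrix-tree theorem shows that this integral equals
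\[
w_0(G,\ell)=(2\pi W^2)^{-b/2}\,\Psi_G(\ell)^{-1/2},
\]
which is nonincreasing in each length. Choose $u$ such that a standard Gaussian variable lies in $[-u,u]$ with probability $e^{-\eta}$. By (S1) and (S2), we always have $S^\ell\leq Cg_{2C_0\ell}$, and there is $\ell_0$ such that, for $\ell\geq\ell_0$,
\[
e^{-\eta}g_\ell(x-y)\mathbf 1_{|x-y|\leq uW\sqrt\ell}\leq S^\ell(x,y)\leq g_\ell(x-y)+\eta\,g_{2C_0\ell}(x-y).
\]
Under the Gaussian measure defining $w_0$, the increment along $e$ has variance at most $W^2\ell_e$. By \v Sid\'ak's inequality \cite{Sidak}, all increments satisfy the constraint on the left with probability at least $e^{-\eta|G|}$. For the upper bound we expand the product over edges. We obtain
\begin{equation}\label{eq:weights}
e^{-2\eta|G|}\,\mathbf 1_{\min_e\ell_e\geq\ell_0}\leq\frac{w(G,\ell)}{w_0(G,\ell)}\leq e^{\eta|G|}\,C^{\#\{e\,:\,\ell_e\leq\ell_0\}}.
\end{equation}

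Let $\varepsilon>0$ be small in terms of $\eta$ and $\ell_0$. For $b>\varepsilon n$, we have $CXb^{-1/4}\leq C\theta\varepsilon^{-1/4}\leq1/2$ if $\theta$ is small. By \eqref{eq:roughb}, these ranks contribute $O(1)$ to both $m_n/\Cat_n$ and $\mathcal T_\beta$. Rank $1$ contributes $O(X)=O(\mathcal T_\beta(X))$. We may therefore assume that $2\leq b\leq\varepsilon n$. Put $s=\sqrt{5b/n}$ and $\kappa=5b/2-3$.

\smallskip\noindent\emph{Upper bound.} By \eqref{eq:binom}, after completing the square,
\[
|\ell|\binom{2n}{n-|\ell|}\leq C\,\Cat_n\,n^{3/2}\sqrt b\;e^{5b/4-s|\ell|}.
\]
Let $G$ have $3b-3-j$ edges. We insert \eqref{eq:weights} into \eqref{eq:scheme} and bound the sum over $\ell$ by an integral, using monotonicity. By \eqref{eq:cond}, the short edges cost a factor $(1+C\sqrt{s\ell_0})^{|G|}$. The contribution of $G$ to $m_{n,b}/\Cat_n$ is thus at most
\[
Ce^{O(\eta)b}\,n^{3/2}e^{5b/4}W^{-b}s^{j-\kappa}\,v(G)\leq Ce^{O(\eta)b}\,a_bX^b\,s^jv(G).
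\]
Each $G$ is obtained by contracting $j$ edges in a rooted one-face cubic map. By Lemma \ref{lem:minor},
\[
\sum_Gs^jv(G)\leq e^{3\eta b}(1+C_\eta s)^{3b}\,V_b\leq e^{O(\eta)b}\,V_b.
\]

\noindent\emph{Lower bound.} Keep only cubic schemes, and lengths of the form $\ell_e=\lceil r_e/s\rceil+\ell_0$ with $|r|\in[\kappa,\kappa+1]$. For these lengths,
\[
|\ell|\binom{2n}{n-|\ell|}\geq c\,\Cat_n\,n^{3/2}e^{-5b/4-O(\eta)b},\qquad
\Psi_G(\ell)\leq s^{-b}\,\Psi_G(r)\prod_e\Big(1+\frac{s(\ell_0+1)}{r_e}\Big).
\]
The event $|r|\in[\kappa,\kappa+1]$ has $\PP_G$-probability at least $c/\sqrt b$. By \eqref{eq:cond}, the logarithm of the last product has mean $O(\eta)b$. The same holds conditionally on this event, because the product decreases with $|r|$ and $\PP_G(|r|\leq\kappa)\geq1/2$. Each $\ell$ comes from a set of values of $r$ of volume at most $s^{|G|}$. Jensen's inequality now gives
\[
\frac{m_{n,b}}{\Cat_n}\geq c\,e^{-O(\eta)b}\,n^{3/2}e^{-5b/4}\,W^{-b}s^{-\kappa}e^{\kappa}\,V_b\geq c\,e^{-O(\eta)b}\,a_bX^b\,V_b.\qedhere
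\]
\end{proof}

To compare the two values of $\beta$, let $\overline{\mathcal T}_\beta\geq\mathcal T_\beta$ be defined like $\mathcal T_\beta$, but with any number of faces. By Lemma \ref{lem:count},
\begin{equation}\label{eq:beta}
\overline{\mathcal T}_1(X)=\overline{\mathcal T}_2(2X).
\end{equation}

\begin{lemma}\label{lem:faces}
For every $\eta>0$, we have $\overline{\mathcal T}_\beta(X)\leq C\,\mathcal T_\beta(e^{5\eta}X)+e^{o(X^4)}$ as $X\to\infty$.
\end{lemma}

\begin{proof}
Let $V_{b,f}$ be the sum of $v(G)$ over rooted cubic maps with rank $b$ and $f$ faces, and let $\varepsilon>0$. By Lemma \ref{lem:count}, the terms with $b>CX^4$ contribute $O(1)$, and those with $f>\varepsilon b$ contribute $e^{o(X^4)}$.

Let $G$ be one of the remaining maps. Choose a tree on its set of faces. For each edge of this tree, choose one side in each of the two faces, and join the two sides by a new edge, with a fixed rule for ordering the new vertices and for twists. The result is a one-face cubic map $G'$ of rank $b'=b+f-1$, which we take orientable if $G$ is. By Cayley's formula with weights, there are at least $(2|G|)^{f-2}$ choices. The map $G$ and these choices are recovered from $G'$ and the set of new edges. Lemma \ref{lem:minor} with $j=3(f-1)$ gives
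\[
(6b-6)^{f-2}\,V_{b,f}\leq\binom{3b'}{f-1}e^{3\eta b}\,C_\eta^{3f}\,V_{b'}.
\]
Since $b\leq CX^4$, we also have $a_bX^b\leq(Cb)^{f-1}a_{b'}X^{b'}$. For small $\varepsilon$ it follows that
\[
V_{b,f}\,a_bX^b\leq Cb\,e^{4\eta b}\,V_{b'}\,a_{b'}X^{b'}.
\]
Each $b'$ arises from at most $b'$ pairs $(b,f)$, and the lemma follows by summation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}.2]
As $\omega\to0$, we have $\varrho\sim2\omega$ and $\log(E^2/4)\sim\omega^4/36$, so \eqref{eq:gain} is equivalent to $\varrho^5/2880$. Take the complex block band, with $n=\lfloor\varrho K\rfloor$ and $\varrho$ fixed. Then $X^4\sim\frac94\varrho^5K$. By Theorem \ref{thm:moments}.1, $X^{-4}\log(m_n/\Cat_n)$ has a limit as $K\to\infty$, and this limit tends to $1/6480$ as $\varrho\to0$.

Proposition \ref{prop:sandwich} applies when $\varrho$ is small. Since $\mathcal T_2$ is increasing, it yields
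\[
\log\mathcal T_2(X)\sim\frac{X^4}{6480}=\frac{X^4}{5\cdot6^4}\qquad\text{as }X\to\infty.
\]
By Lemma \ref{lem:faces} and \eqref{eq:beta}, we deduce that $\log\mathcal T_1(X)\sim X^4/(5\cdot3^4)$. A second application of Proposition \ref{prop:sandwich}, now to an arbitrary band, gives the result.
\end{proof}

\section{Extreme values of the spectrum}

We prove Theorems \ref{thm:main} and \ref{thm:block} together. After passing to a subsequence, we are in one of the three cases below. In each of them we keep $A=\log(N/W^{6/5})$, and we define a scale $\delta$, energies $\mathsf E(u)$ and a function $\phi(u)$, for $u$ near $1$.
\begin{enumerate}[label=(\alph*)]
\item In Theorem \ref{thm:main}, $\delta$ is given by \eqref{eq:Adelta}, $\mathsf E(u)=2+\delta u$ and $\phi(u)=u^{5/4}$.
\item In Theorem \ref{thm:block} with $E_N\to E_*\in(2,\infty)$, we take $\delta=E_N$, $\mathsf E(u)=\delta u$ and $\phi(u)=I(uE_*)/I(E_*)$.
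\item In Theorem \ref{thm:block} with $E_N\to\infty$, we take $\delta=E_N$, $\mathsf E(u)=\delta u$ and $\phi(u)=u^2$.
\end{enumerate}
In all cases $\phi(1)=1$, and the normalizing factor in the theorem is equivalent to $A\phi'(1)/\delta$.

Let $n_*=\lceil A^3\mathsf E(1)/\delta\rceil$. In case (a) with $A<\log^2W$, let $L=W^{6/5}A^{20}$. Otherwise, let $L=2C_0Wn_*$. Let $B=AL$, and round $L$ and $B$ up to multiples of $P$. Then $B=W^{6/5}e^{o(A)}$. We claim that, for large $N$, both on $\Z$ and on $\Z/N\Z$,
\begin{equation}\label{eq:far}
m_j^{\geq L}\leq4^j\,W^{-6/5}e^{-A^2}\qquad\text{for all }j\leq n_*.
\end{equation}
For the second choice of $L$, the left side vanishes. For the first choice, $n_*\asymp A^{11/5}W^{4/5}$, and Lemma \ref{lem:rough} bounds the left side by $C4^jj^{-3/2}\exp(CA^{11}-cA^{19}(n_*/j)^{1/4})$, which suffices.

\subsection{The tail in a box}

Let $\Lambda=\{1,\dots,B\}$ and $q(E)=\PP(\lmax(H_\Lambda)>E)$.

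\begin{proposition}\label{prop:tail}
For $u$ in a neighbourhood of $1$, we have $-A^{-1}\log q(\mathsf E(u))\to\phi(u)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:tail} and Corollary \ref{cor:dos}]
Since all terms in Wick's formula are nonnegative,
\begin{equation}\label{eq:box}
(B-2L)\,(m_n-m_n^{\geq L})\leq\EE\tr H_\Lambda^{2n}\leq B\,m_n.
\end{equation}
Let $\nu(E)$ be the number of eigenvalues of $H_\Lambda$ above $E$.

\smallskip\noindent\emph{Case (a).} For $\theta>0$, take $n=\lfloor\theta A/\delta\rfloor$. Then $n/W\to0$, $X^4\sim(12\beta/5)^4\theta^5A$ and $Bn^{-3/2}=e^{o(A)}$. By \eqref{eq:far}, \eqref{eq:box} and Theorem \ref{thm:moments}.2,
\[
\frac1A\log\EE\tr(H_\Lambda/2)^{2n}\longrightarrow\frac{4^4\theta^5}{5^5}=\sup_{u>0}\,(\theta u-u^{5/4}).
\]
The expectation is a Laplace transform of the mean counting measure of the points $\frac2\delta\log\frac{|\lambda|}2$, where $\lambda$ runs over the eigenvalues. Markov's inequality bounds the tail of this measure from above. The limit is differentiable in $\theta$, so the tilted measure concentrates at $u=(4\theta/5)^4$, as in the G\"artner--Ellis theorem. This gives the matching lower bound. Since $H$ and $-H$ have the same law,
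\begin{equation}\label{eq:count}
\EE\,\nu(2+\delta u)=\exp\big(-A(u^{5/4}+o(1))\big)\qquad\text{for every }u>0.
\end{equation}
Let $n_0=\lfloor W^{4/5}\rfloor$. For $E\geq2$ we have $\nu(E)\leq\tr(H_\Lambda/2)^{2n_0}$. Lemma \ref{lem:rough} then gives $\|\nu(E)\|_p\leq e^{o(A)}$ for each fixed $p$. By H\"older's inequality,
\[
q(E)\leq\EE\,\nu(E)\leq e^{o(A)}\,q(E)^{1-1/p}.
\]
We conclude by letting $p\to\infty$.

\smallskip\noindent\emph{Case (b).} By \eqref{eq:Legendre}, the limit in Theorem \ref{thm:moments}.1 has derivative $\log E^2$ with respect to $\varrho$. The same argument gives $\EE\,\nu(E)=e^{-KI(E)+o(K)}$ for $E>2$. Here $\nu(E)\leq B=e^{o(A)}$, so $q(E)$ has the same logarithmic asymptotics.

\smallskip\noindent\emph{Case (c).} For a unit vector $\psi$, the variance of $\langle\psi,H\psi\rangle$ is at most $1/(3K)$, with equality for coordinate vectors. The norm of $H_\Lambda$ is at most three times the largest norm of its $K\times K$ blocks, so
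\[
\EE\lmax(H_\Lambda)\leq C\big(1+\sqrt{(\log B)/K}\big)=o(E_N).
\]
Gaussian concentration and the bound $\lmax(H_\Lambda)\geq H_{11}$ give $-\log q(uE_N)\sim\frac32Ku^2E_N^2\sim Au^2$.

\smallskip
Corollary \ref{cor:dos} follows from the argument for \eqref{eq:count} and its analogue in case (b), with $W^{6/5}m_n$ in place of $\EE\tr H_\Lambda^{2n}$. For its first statement, take $A=\frac{12\beta}5W\delta^{5/4}$.
\end{proof}

We now sharpen this logarithmic estimate. The use of Ehrhard's inequality to control the density of a Gaussian supremum is classical, see \cite{Lifshits}.

\begin{lemma}\label{lem:ehrhard}
There is $\hat E_N=\mathsf E(1+o(1))$ such that, locally uniformly in $y\in\mathbb R$,
\[
\frac NB\,q\Big(\hat E_N+\frac{y\,\delta}{A\phi'(1)}\Big)\longrightarrow e^{-y}.
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality \cite{Ehrhard} states that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. Since $\lmax$ is convex, the function $\zeta(u)=\Phi^{-1}(1-q(\mathsf E(u)))$ is concave.

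By Proposition \ref{prop:tail}, $\zeta/\sqrt{2A}$ converges to $\sqrt\phi$ near $1$. The limit is continuously differentiable, so by concavity the one-sided derivatives converge locally uniformly. Hence, almost everywhere and uniformly near $1$,
\[
-\frac d{du}\log q(\mathsf E(u))=\zeta'\,\frac{\Phi'(\zeta)}{1-\Phi(\zeta)}\sim\zeta\zeta'\sim A\phi'(u).
\]
Define $\hat E_N$ by $q(\hat E_N)=B/N=e^{-A+o(A)}$. Then $\hat E_N=\mathsf E(1+o(1))$ by Proposition \ref{prop:tail}, and the lemma follows by integration.
\end{proof}

\subsection{Proof of the limit laws (Theorems \ref{thm:main} and \ref{thm:block})}

Cover $\Z/N\Z$ by $M=\lceil N/(B-2L)\rceil$ arcs $\Lambda_i=\Lambda+i(B-2L)$. Note that $M\sim N/B$. To each site $x$ we assign one of these arcs, denoted by $\Lambda(x)$, whose complement is at distance at least $L$ from $x$. The restriction of $H_N$ to each arc has the law of $H_\Lambda$. Let $\lambda^*$ be the maximum of $2$ and of the eigenvalues of all these restrictions.

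\begin{lemma}\label{lem:decouple}
With probability tending to $1$, we have $\lmax(H_N)\leq\lambda^*+C\delta/A^2$.
\end{lemma}

\begin{proof}
Let $\sigma=2\mathsf E(1)$, $Q=\sigma+H_N$ and $n=n_*$. By Proposition \ref{prop:tail} with $u>1$, and by symmetry, all the restrictions have norm at most $\sigma$ with probability tending to $1$. On this event, $0\leq Q_{\Lambda_i}\leq\sigma+\lambda^*$ for every $i$. Denoting the coordinate vectors by $\mathbf e_x$, we have
\begin{equation}\label{eq:split}
(\sigma+\lmax(H_N))^{2n}\leq\sum_x\|Q^n\mathbf e_x\|^2\leq2\sum_i\tr Q_{\Lambda_i}^{2n}+2\sum_x\big\|(Q^n-Q^n_{\Lambda(x)})\mathbf e_x\big\|^2 .
\end{equation}
The last sum only involves closed walks of diameter at least $L$. By \eqref{eq:far}, its mean is at most
\[
N\sum_j\binom{2n}{2j}\sigma^{2n-2j}\,m_j^{\geq L}\leq e^{A-A^2}(\sigma+2)^{2n}.
\]
For the other sum, take $n_0=\lfloor W^{4/5}\rfloor$ in case (a) and $n_0=0$ otherwise. On the above event,
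\[
\sum_i\tr Q_{\Lambda_i}^{2n}\leq(\sigma+\lambda^*)^{2n}\,\Sigma,\qquad\text{where }\ \Sigma=\sum_i\tr\Big(\frac{Q_{\Lambda_i}}{\sigma+2}\Big)^{2n_0}.
\]
In cases (b) and (c), $\Sigma\leq2N\leq e^{2A}$. In case (a), Lemma \ref{lem:rough} gives $m_j\leq C\,\Cat_j$ for $j\leq n_0$, and the binomial expansion yields $\EE\Sigma\leq CNn_0^{-3/2}\leq Ce^A$.

With probability tending to $1$, the right side of \eqref{eq:split} is therefore at most $e^{3A}(\sigma+\lambda^*)^{2n}$. Taking roots gives an error of order $\sigma A/n=O(\delta/A^2)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:block}]
Fix $y\in\mathbb R$, and let $E=\hat E_N+y\delta/(A\phi'(1))$ and $E'=E-C\delta/A^2$. For large $N$ we have $E'>2$. By Lemma \ref{lem:ehrhard}, both $q(E)$ and $q(E')$ are equivalent to $e^{-y}B/N$.

The restrictions of $H_N$ to disjoint arcs are independent, and their eigenvalues are at most $\lmax(H_N)$. Hence
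\[
\PP(\lmax(H_N)\leq E)\leq(1-q(E))^{\lfloor N/B\rfloor}\longrightarrow\exp(-e^{-y}).
\]

For the other bound, fix an integer $k>e^{-y}$. After discarding $O(k)$ of the arcs $\Lambda_i$, we can split the others into $k$ groups of at most $M/k$ arcs, in such a way that different groups cover disjoint sets of sites. We apply a union bound within each group, and independence between groups. This gives
\[
\PP(\lambda^*\leq E')\geq\Big(1-\frac{Mq(E')}k\Big)^k-O(kq(E'))\longrightarrow\Big(1-\frac{e^{-y}}k\Big)^k.
\]
By Lemma \ref{lem:decouple}, the limit on the right is a lower bound for $\liminf\PP(\lmax(H_N)\leq E)$. Letting $k\to\infty$ proves both theorems.
\end{proof}

\end{document}
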